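\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Infinite packings by integral Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

A Lagrangian torus is \emph{integral} if every disk with boundary on it has integer area. In \cite{hk}, Hind and Kerman ask how many disjoint integral Lagrangian tori fit into a given compact, or precompact, symplectic manifold. In a planar domain this number is bounded by the area. In a domain of $\RR^{2n}$, integrality rules out both small tori and nearby parallel copies of a given torus, and the Bohr--Sommerfeld rule of geometric quantization suggests an answer comparable to the volume. Before any such count can be made, a more basic question has to be settled.

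\bigskip

\noindent\textit{Is every collection of disjoint integral Lagrangian tori in a bounded domain of $\RR^{2n}$ finite?}

\bigskip

We show that in all sufficiently high dimensions the answer is no. Finiteness fails within the Hamiltonian isotopy class of the monotone Clifford torus, and in fact within the Hamiltonian isotopy class of every closed Lagrangian submanifold of $\RR^{2n}$.

\subsection{Results}

Let $D(a)\subset\CC$ be the open disk of area $a$ about the origin, and let $P^n(a)=D(a)^n\subset\CC^n$. We say that a compact subset $L$ of a symplectic manifold $M$ \emph{packs $M$ infinitely} if there are compactly supported Hamiltonian diffeomorphisms $\phi_1,\phi_2,\dots$ of $M$ such that the sets $\phi_i(L)$ are pairwise disjoint.

\begin{theorem}\label{one}
There are constants $n_0\in\NN$ and $R>2$ with the following property. For every $n$, each compact submanifold of $\CC^n$ which lies in $\overline{P^n(1)}$ and has codimension at least $n_0$ packs $P^n(R)$ infinitely. In particular, if $n\geq n_0$, then every closed Lagrangian submanifold in $\overline{P^n(1)}$ packs $P^n(R)$ infinitely.
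\end{theorem}

The Clifford torus $L^n=(\partial D(1))^n$ is monotone and integral. It stays integral when $P^n(R)$ is embedded in a symplectic manifold whose form has integer periods. So, by rescaling and Darboux's theorem, we get the following consequence.

\begin{corollary}\label{cor}
Let $(M,\omega)$ be a closed symplectic manifold of dimension at least $2n_0$. Each point of $M$ has a neighborhood in which every closed Lagrangian submanifold packs $M$ infinitely. If $\omega$ has integer periods, then for all large integers $k$ the manifold $(M,k\omega)$ contains infinitely many disjoint integral Lagrangian tori.
\end{corollary}

For the Clifford torus the size of the polydisk can be made optimal, at the price of raising the dimension.

\begin{theorem}\label{two}
Let $a>2$. For all sufficiently large $n$, the Clifford torus $L^n$ packs $P^n(a)$ infinitely. In particular, $P^n(a)$ contains infinitely many disjoint integral Lagrangian tori.
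\end{theorem}

The condition $a>2$ is sharp. For $1<a\leq2$, every integral Lagrangian torus in $P^n(a)$ intersects $L^n$. This follows from \cite[Theorem 1.1]{hk} when $n=2$, and from the recent work of Faisal \cite[Theorem 1]{fa} for all $n$.

\subsection{Overview}

A submanifold of large codimension lies in the product of a polydisk with a set $K$ which is \emph{thin}, meaning that its size is at most that of a hypersurface. We prove Theorem \ref{one} by embedding the product of such a set with a strip of infinite area into a bounded domain (Theorem \ref{strip}).

This embedding problem is first turned into one about Hamiltonian flows. Let $F_s$ be a family of nonnegative functions whose values near a compact set $Z$ are constants tending to infinity. Suppose that their time one maps are also generated by Hamiltonians which depend smoothly on $s$ and have a common upper bound. Then the product of $Z$ with an infinite strip embeds in a bounded domain (Proposition \ref{embed}).

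To find such a family we trade functions for one another, by moves whose cost does not depend on the size of the functions. The main step trades a bump function on a disk, in one factor of $\CC^n$, for a bump function on a much smaller disk. The flow of the first function is dominated by a product of conjugates of the flow of the second, and the conjugations produce an error which is controlled by a displacement energy. In a single factor this error is as large as the function we started with. The key observation is that the same conjugation can be performed in $m$ factors simultaneously for the same displacement energy (Lemma \ref{diagonal}). The error per factor is then of order $1/m$, and for large $m$ it can be absorbed. This is where high dimension is needed. Iterating, we descend to arbitrarily small scales at a bounded total cost. At these scales the thinness of $K$ lets us spread what remains until it is uniformly small.

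Theorem \ref{two} is deduced from Theorem \ref{one} by repeated symplectic folding.

\subsection{Commentary and further questions}

Hind and Kerman showed in \cite{hk} that the integral product tori in $P^2(a)$ leave room for another integral torus when $a>2$, and Hicks and Mak \cite{hm} extended this to narrower polydisks. In the opposite direction, the intersection theorem of \cite{hk} was extended to further del Pezzo surfaces by Boustany \cite{bo}, and to all monotone toric manifolds by Faisal \cite{fa}.

Infinite packings by certain \emph{irrational} tori were already known. In dimensions six and higher they come from the work of Chekanov and Schlenk \cite{ch,cs}, as observed by Brendel in \cite{br}. Four dimensional examples are due to Brendel and Kim \cite{bk}. These packings consist of accumulating fibers of a moment map, and so this mechanism is not available for integral tori. We know of no earlier infinite packing of a bounded domain by integral tori, or by Hamiltonian images of a monotone torus. Packings by Hamiltonian images of a closed Lagrangian are always countable, by \cite{bcc}, so the packings found here have the largest possible cardinality.

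Ginzburg and G\"urel point out in \cite[Section 4]{gg} that Lagrangian Poincar\'e recurrence might be a consequence of an upper bound for packings. Polterovich and Shelukhin \cite{ps}, building on work of Mak and Smith \cite{ms}, proved such a bound for certain tori in $S^2\times S^2$ and deduced recurrence from it. Bro\'ci\'c and Shelukhin \cite{bs} then disproved recurrence for some irrational tori, and proposed the Bohr--Sommerfeld or rational Lagrangians as the class for which it might survive. By Corollary \ref{cor}, recurrence for this class can not in general come from a packing bound. There is not even a bound on the first return time (Remark \ref{return}).

Several ideas in the proof are borrowed. The spreading of a Hamiltonian over disjoint copies of its support is due to Sikorav \cite{si}; see also \cite{bip}. The estimate of a commutator by four times a displacement energy is due to Eliashberg and Polterovich \cite{ep}. Lemma \ref{toric} uses Chekanov's isotopy between product tori \cite{ch}, in a form close to that in \cite{br}. Folding, and the use of regions bounded by graphs of Hamiltonians, go back to Lalonde and McDuff \cite{lm}. Homotopies of positive loops were used to construct embeddings in \cite{ekp}, and Edtmair combined graphs with commutators to construct ball packings in \cite{ed}. In \cite{ps} packings are used to bound the growth of the Hofer norm, and Proposition \ref{embed} can be read as a partial converse.

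The constant $n_0$ can be computed from the proof, but it is enormous and we have not tried to reduce it. Our method says nothing about dimension four, where the question of \cite{hk} was first studied.

\begin{question}
Does some bounded domain in $\RR^4$ contain infinitely many disjoint integral Lagrangian tori? If not, what is the lowest dimension in which this happens?
\end{question}

\begin{question}
The dimension needed in our proof of Theorem \ref{two} grows like $\log\frac1{a-2}$ as $a\to2$. Can it be chosen independently of $a$?
\end{question}

\begin{question}
Is there, for some $n$, a compactly supported Hamiltonian diffeomorphism $\phi$ of $\CC^n$ with $\phi^k(L^n)\cap L^n=\emptyset$ for all $k\geq1$?
\end{question}

\section{Conventions and notation}

We use the form $\omega=\sum dx_i\wedge dy_i$ and the convention $\omega(X_H,\cdot)=-dH$. The flow of a possibly time-dependent Hamiltonian $H$ is denoted by $\phi^t_H$, and $\phi_H=\phi^1_H$. If $g$ is a symplectomorphism, then the paths $\phi^t_G\phi^t_H$, $(\phi^t_H)^{-1}$ and $g\phi^t_Hg^{-1}$ are generated by
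\begin{equation}\label{rules}
G_t+H_t\circ(\phi^t_G)^{-1},\qquad -H_t\circ\phi^t_H\qquad\text{and}\qquad H_t\circ g^{-1},
\end{equation}
respectively. The \emph{suspension}
\begin{equation}\label{susp}
(t,p,x)\mapsto\big(t,\,p+H_t(\phi^t_H(x)),\,\phi^t_H(x)\big)
\end{equation}
preserves $dt\wedge dp+\omega$. Two functions \emph{commute} if their Poisson bracket vanishes, and in this case $\phi_{F+F'}=\phi_F\phi_{F'}$. To \emph{cut off} a Hamiltonian isotopy along a compact set $Q$ is to multiply its Hamiltonian by a compactly supported function, with values in $[0,1]$, which equals $1$ near the trace of $Q$. This does not change the motion of $Q$.

For $u\in\CC^d$ we set $|u|=\max_i|u_i|$. A compact set $K\subset\CC^j$ is \emph{thin} if there is a constant $C$ such that, for every $0<\delta\leq1$, it can be covered by at most $C\delta^{1-2j}$ sets of the form $\{|y-y_0|\leq\delta\}$. The image of a compact manifold of dimension less than $2j$ under a smooth map is thin.

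Two cutoff functions are fixed throughout. The first is a smooth function $b\colon\CC\to[0,1]$ which is a nonincreasing function of $|z|$, equals $1$ for $|z|\leq1$, and vanishes for $|z|\geq2$. For $r>0$ and $u\in\CC^d$ we set
$$b_r(u)=\prod_{i=1}^d b(u_i/r)\qquad\text{and}\qquad X(u)=b_{30}(u).$$
The second is a smooth function $\theta\colon\RR\to[0,1]$ with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$, $0\leq\theta'\leq2$, and $\theta'=1$ on $[\frac13,\frac23]$.

\section{Proof of Theorem \ref{one}.}

Let $\Sigma=[-1,1]\times[-1,\infty)$ be the half strip in a copy of $\CC$ with real coordinates $(t,p)$. We will establish the following stronger statement.

\begin{theorem}\label{strip}
There are constants $m\in\NN$ and $R>2$ with the following property. For every $j\geq1$ and every thin set $K\subset\overline{P^j(1)}$ there is an injective map
$$\iota\colon\Sigma\times\overline{P^{m+3}(1)}\times K\to P^{m+4+j}(R)$$
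which is the identity where $p\leq1$, and whose restriction to any compact subset extends to a symplectomorphism of $\CC^{m+4+j}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{one}, assuming Theorem \ref{strip}]
Set $n_0=2m+9$. Let $L\subset\overline{P^n(1)}$ be a nonempty compact submanifold of codimension at least $n_0$, and write $n=m+4+j$. Then $\dim L\leq2j-1$, so the projection $K$ of $L$ to the last $j$ coordinates is thin. For $r\geq0$ let $L_r$ be the translate of $L$ by $3r$ in the $p$-direction. These sets lie in the domain of $\iota$, we have $\iota(L_0)=L$, and the sets $\iota(L_i)$ for $i\in\NN$ are pairwise disjoint.

Given $i$, choose a symplectomorphism $\Phi$ which agrees with $\iota$ on the union of the $L_r$ with $r\leq i$. For $r\leq i$, the time $r$ map of the function $3t\circ\Phi^{-1}$ takes $L$ to $\iota(L_r)$. Cutting off this flow along $L$ gives a Hamiltonian diffeomorphism which is compactly supported in $P^n(R)$ and takes $L$ to $\iota(L_i)$.
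\end{proof}

\begin{remark}\label{return}
The time one map $\phi$ of this cut off flow satisfies $\phi^k(L)\cap L=\emptyset$ for $1\leq k\leq i$, and $i$ is arbitrary.
\end{remark}

\subsection{Comparing families of Hamiltonians}

Let $U\subset\CC^n$ be a bounded open polydisk. A \emph{family} is a smooth function $F=F_s(x)$ on $[0,\infty)\times\CC^n$ such that, for $s$ in any bounded interval, the functions $F_s$ are supported in a common compact subset of $U$. Each $F_s$ is regarded as an autonomous Hamiltonian. Families $G^s_t$ of time-dependent Hamiltonians are defined in the same way. Poisson brackets, flows and compositions are always formed for each $s$ separately.

\begin{definition}
Let $e\geq0$ and $s_0\geq0$, and let $F$ and $F'$ be families which vanish for $s\leq s_0+1$. We write $F\preceq F'$, with \emph{cost} $e$ and \emph{delay} $s_0$, if there is a family $G^s_t$, for $t\in[0,1]$, such that
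$$\phi_{G^s}=\phi_{F'_s}^{-1}\phi_{F_s},\qquad G^s_t\leq e,\qquad\text{and}\qquad G^s=0\ \text{ for }s\leq s_0.$$
\end{definition}

No lower bound is imposed on $G$. The delay will be used to ensure that certain infinite compositions are locally finite in $s$. In items (1), (2) and (4) below, the delay is a fixed number $s_0$ and all families vanish for $s\leq s_0+1$.

\begin{lemma}\label{calc}
The relation $\preceq$ has the following properties.
\begin{enumerate}
\item If $F\leq F'+e$, then $F\preceq F'$ with cost $e$.
\item If $F\preceq F'$ with cost $e$ and $F'\preceq F''$ with cost $e'$, then $F\preceq F''$ with cost $e+e'$.
\item Suppose that $F_\ell\preceq F'_\ell$ with cost $e_\ell$ and delay $s_\ell$, where either the index set is finite or $s_\ell\to\infty$. If the $F_\ell$ commute with each other, and the $F'_\ell$ commute with each other, then $\sum F_\ell\preceq\sum F'_\ell$ with cost $\sum e_\ell$ and delay $\min s_\ell$.
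\item If $g=\phi_H$, where $H$ is compactly supported in $U$ and $|H|\leq e$, then $F\preceq F\circ g$ with cost $2e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{rules}, upper bounds for generating Hamiltonians add under composition and are unchanged by conjugation. This gives (2). For (1), note that $\phi_{F'}^{-t}\phi_F^t$ is generated by $(F-F')\circ\phi^t_{F'}$. Assertion (3) follows from the identity
\begin{equation}\label{telescope}
(f'_1\cdots f'_k)^{-1}f_1\cdots f_k=\prod_{\ell=1}^k g_\ell^{-1}\big((f'_\ell)^{-1}f_\ell\big)g_\ell,\qquad g_\ell=f'_{\ell+1}\cdots f'_k,
\end{equation}
which holds in any group. On a bounded interval of $s$ only finitely many of the families, and of the generating Hamiltonians, are nonzero. So the resulting Hamiltonians form a smooth family.

For (4), we have $\phi_{F\circ g}^{-1}\phi_F=g^{-1}(\phi_F^{-1}g\phi_F)$. Since $\phi_{F_s}$ is the identity for $s\leq s_0+1$, this expression is unchanged if $g$ is replaced by $g_s=\phi_H^{\theta(s-s_0)}$. Both $g_s$ and $g_s^{-1}$ are generated by families which are bounded by $e$ and vanish for $s\leq s_0$.
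\end{proof}

By (1) and (3), we may add a family to both sides of a relation, at no cost, provided it commutes with both sides. This includes subtraction. Note also that the cost in (4) does not depend on $F$.

\subsection{From upper bounds to embeddings}

Set $I=[\frac43,\frac53]$.

\begin{proposition}\label{embed}
Let $F\geq0$ be a family such that $F\preceq0$ with cost $e$ and delay $0$. Let $Z\subset U$ be compact. Suppose that each $F_s$ is equal to a constant $f(s)$ near $Z$, where $f$ is nondecreasing and unbounded. Then there is an injective map
$$\iota\colon I\times[-1,\infty)\times Z\to(0,2)\times[-1,2e+2)\times U$$
which is the identity where $p\leq0$, and whose restriction to any compact subset extends to a symplectomorphism of $\RR^2\times\CC^n$.
\end{proposition}

\begin{proof}
Let $G^s_t\leq e$ be a family with $\phi_{G^s}=\phi_{F_s}$ and $G^0=0$. Set
$$\psi^s_t=\begin{cases}\phi_{G^s}^{\theta(t)}&\text{for }t\leq1,\\[2pt] \phi_{F_s}^{1-\theta(t-1)}&\text{for }t\geq1.\end{cases}$$
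This depends smoothly on $(s,t)$, and it is the identity if $s=0$ or $t\notin(0,2)$. As a path in $t$ it is generated by the Hamiltonian $H^s_t$ which equals $\theta'(t)G^s_{\theta(t)}$ for $t\leq1$ and $-\theta'(t-1)F_s$ for $t\geq1$. In particular $H^s_t\leq2e$.

Let $\Theta_s$ be the suspension \eqref{susp} of $H^s$. It maps $\{p\leq0\}$ onto $\{p\leq H^s_t(x)\}$. As $s$ varies, the $\Theta_s$ form a symplectic isotopy starting at the identity. Its vector field has no $\partial_t$ component, and vanishes unless $t\in(0,2)$ and $x$ lies in a compact subset of $U$. So the isotopy is generated by functions $E_s(t,x)$ which are independent of $p$ and vanish outside $(0,2)\times U$.

Choose a function $\kappa(p)$ which equals $1$ for $p\leq2e+1$ and $0$ for $p\geq2e+2$. The vector field of $\kappa E_s$ is bounded for bounded $s$, and we let $\hat\Theta_s$ be its flow. The $\Theta_s$-trajectories which start in $\{p\leq0\}$ remain in $\{p\leq2e\}$. Hence $\hat\Theta_s=\Theta_s$ on $\{p\leq0\}$. Moreover, $\hat\Theta_s$ is the identity outside $\Omega=(0,2)\times(-\infty,2e+2)\times U$. It follows that
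\begin{equation}\label{box}
\hat\Theta_s^{-1}\big(\Omega\cap\{p\geq H^s_t(x)\}\big)=(0,2)\times[0,2e+2)\times U.
\end{equation}

For $t\in I$ and $x\in Z$ we have $\psi^s_t(x)=x$ and $H^s_t(x)=-f(s)$, and so $\Theta_s(t,p,x)=(t,p-f(s),x)$. Therefore the vector field of $\hat\Theta_s$ equals $-f'(s)\partial_p$ on $I\times(-\infty,0]\times Z$. Consider the symplectomorphisms
$$\Phi_s(t,p,x)=\hat\Theta_s^{-1}(t,p-f(s),x).$$
Let $(t,p,x)\in I\times\RR\times Z$ and suppose that $f(s_1)\geq p$. For $s\geq s_1$, the curve $s\mapsto(t,p-f(s),x)$ stays in $\{p\leq0\}$, and so it is a trajectory of $\hat\Theta_s$. Thus $\Phi_s(t,p,x)$ is independent of $s\geq s_1$. We define $\iota(t,p,x)$ to be this point.

On any compact subset $\iota$ agrees with $\Phi_s$ for large $s$, and in particular $\iota$ is injective. If $p\leq0$ we may take $s=0$, so $\iota$ is the identity there. If $0\leq p\leq f(s)$, then $H^s_t(x)\leq p-f(s)\leq0$, and \eqref{box} shows that $\iota(t,p,x)$ lies in the required set.
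\end{proof}

\subsection{A polydisk and a sequence of scales}

We now construct a family to which Proposition \ref{embed} applies. Let $\lambda\geq30$ and $m\in\NN$ be parameters. They will be fixed in Section \ref{finish}. We work in $\CC^{m+3+j}$, with coordinates
$$\zeta=(\zeta_1,\zeta_2)\in\CC^2,\qquad z_0,z_1,\dots,z_m\in\CC,\qquad y\in\CC^j,$$
and we take $U=\{|x|<100\lambda\}$. All isotopies are cut off inside $U$.

A \emph{block} is one of the variables $z_0,\dots,z_m,y$. Its complex dimension is denoted by $d$. A \emph{weight} in some of the coordinates is a smooth nonnegative function of $s$ and these coordinates, which vanishes for $s\leq s_0+1$ and vanishes whenever one of the coordinates has modulus at least $10\lambda$. Until Section \ref{finish}, the number $s_0$ is arbitrary and all relations have delay $s_0$.

Costs will be written using the symbol $O(\cdot)$. The implied constants may depend on $\lambda$, on $m$, and on the dimension $d$ of the blocks being moved. \emph{They never depend on the weight or on the delay.}

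Fix a smooth function $\chi(\zeta)$ with values in $[0,1]$, which depends only on $|\zeta_1|$ and $|\zeta_2|$, equals $1$ near the point $(0,\frac12)$, and is supported in
$$\big\{|\zeta_1|^2\leq\tfrac1{10},\ \tfrac2{10}\leq|\zeta_2|^2\leq\tfrac3{10}\big\}.$$
For $\ell\geq0$ set $r_\ell=\lambda^{1-\ell}$, and define
$$Y_\ell=r_\ell^{-2}\,b_{r_\ell}(z_0)\,\chi(\zeta)\prod_{i=1}^mX(z_i),\qquad Y'_\ell=Y_\ell\cdot\frac1m\sum_{i=1}^mb_1(z_i).$$
The functions $Y_\ell$ all have the same integral, and they concentrate near $z_0=0$ as $\ell$ grows. Our aim is to trade $Y_\ell$ for a multiple of $Y_{\ell+1}$, with a factor that is independent of $\lambda$. This takes three moves.

\subsection{A lattice move}

For $0<\delta\leq1$, let $\Lambda_\delta=5\delta\ZZ^{2d}\cap[-10,10]^{2d}\subset\CC^d$. Then
$$\delta^{-2d}\leq|\Lambda_\delta|\leq(5/\delta)^{2d}.$$
The functions $b_\delta(u-v)$, for $v\in\Lambda_\delta$, have disjoint supports, and $X=1$ on these supports. For $S\subset\Lambda_\delta$ we set $h_S(u)=\sum_{v\in S}b_\delta(u-v)$.

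\begin{lemma}\label{lattice}
Let $u$ be a block and let $W$ be a weight in all the other coordinates. For any $S\subset\Lambda_\delta$ we have, with cost $O(\delta)$,
$$Wh_S(u)\preceq|S|\,Wb_\delta(u)\qquad\text{and}\qquad Wh_S(u)\preceq|S|\,\delta^{2d}\,WX(u).$$
\end{lemma}

\begin{proof}
For $c\colon\Lambda_\delta\to\RR$, set $F_c=W\sum_vc(v)b_\delta(u-v)$. These families all commute. We claim that $F_c\preceq F_{c'}$, with cost $O(\delta)$, whenever $c$ and $c'$ have the same sum.

In this case $c-c'$ is a linear combination of differences of indicator functions of adjacent points of $\Lambda_\delta$. Grouping these differences by direction, we get
$$F_c-F_{c'}=\sum_{i=1}^{2d}\big(F_{c_i}-F_{c_i}\circ g_i\big),$$
where $g_i$ is translation by $5\delta$ in the $i$th real direction of $u$, and each $F_{c_i}\circ g_i$ is again one of our commuting families. The equation still holds after $g_i$ is cut off along $\{|x|\leq10\lambda\}$, and the cut off map is generated by a Hamiltonian of size $O(\delta)$. The claim now follows from (3) and (4) of Lemma \ref{calc}.

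Let $c$ be the indicator function of $S$. Taking $c'$ to be supported at $0$ gives the first relation. Taking $c'$ to be the constant $|S|/|\Lambda_\delta|$, we have $F_{c'}\leq|S|\delta^{2d}WX(u)$, which gives the second.
\end{proof}

\subsection{A toric move}

The next move shrinks a large disk to one of radius comparable to $1$. It is the reason for including the coordinates $\zeta$.

\begin{lemma}\label{toric}
Let $u$ be one of $z_0,\dots,z_m$, and let $W$ be a weight in all the coordinates other than $\zeta$ and $u$. For $r\in\{30,\lambda\}$ we have, with cost $O(1)$,
$$W\chi(\zeta)\,b_r(u)\preceq61r^2\,W\chi(\zeta)\,b_1(u).$$
\end{lemma}

\begin{proof}
Set $\rho_i=|\zeta_i|^2$, $\rho=|u|^2$ and $\beta=\rho_2-\rho_1$. On the open set $\mathcal O=\{\rho>\rho_1\}\subset\CC^3$, introduce the functions
$$\vartheta=\arg u,\qquad\eta=e^{-i\vartheta}\zeta_2,\qquad\varrho=\rho+\rho_2.$$
The map $(\zeta_1,\eta,\varrho,\vartheta)$ identifies $\mathcal O$ with the subset $\{\varrho>|\zeta_1|^2+|\eta|^2\}$ of $\CC^2\times\RR\times S^1$, with the form $\omega+\frac12d\varrho\wedge d\vartheta$. So $U(2)$ acts on $\mathcal O$ in a Hamiltonian fashion through the coordinates $(\zeta_1,\eta)$. Follow a path in $U(2)$ from the identity to the exchange of $\zeta_1$ and $\eta$. Then follow a path of unitary maps of $(\zeta_1,\zeta_2)$ which ends at the exchange of $\zeta_1$ and $\zeta_2$. The resulting map $g$ takes $\mathcal O$ onto $\{\rho>\rho_2\}$, and acts by
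\begin{equation}\label{chek}
(\rho_1,\rho_2,\rho)\mapsto(\rho_1,\rho_2,\rho+\beta).
\end{equation}

Choose a smooth function $E\colon\RR\to[0,60r^2]$ which is supported in $[\frac12,4r^2+2]$, is nonincreasing on $[1,\infty)$, and has slope $-10$ on $[1,4r^2+1]$. On the support of $\chi$ we have $\frac1{10}\leq\beta\leq\frac3{10}$. There, the difference $E(\rho)-E(\rho+\beta)$ is at least $1$ for $1\leq\rho\leq4r^2$, is nonnegative for $\rho\geq1$, and is at least $-60r^2$ for $\rho\leq1$. Hence
\begin{equation}\label{tent}
W\chi\,b_r(u)\leq W\chi E(\rho)-W\chi E(\rho+\beta)+61r^2\,W\chi\,b_1(u).
\end{equation}

On the support of $\chi E(\rho+\beta)$ we have $\rho\geq\frac2{10}>\rho_1$, so this support is a compact subset $Q$ of $\mathcal O$. By \eqref{chek}, $g$ maps $Q$ onto the support of $\chi E(\rho)$. The isotopy keeps $Q$ inside $\{\rho_1+\rho_2\leq1,\ \rho\leq4r^2+3\}$. Extend it trivially to the other coordinates, and cut it off along the product of $Q$ with the polydisk of radius $10\lambda$. This gives a map $\hat g$, generated by a Hamiltonian of size $O(1)$, such that
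$$\big(W\chi E(\rho)\big)\circ\hat g=W\chi E(\rho+\beta).$$
By Lemma \ref{calc}(4), we have $W\chi E(\rho)\preceq W\chi E(\rho+\beta)$ with cost $O(1)$. All the terms in \eqref{tent} commute, and so the lemma follows.
\end{proof}

\subsection{A diagonal move}

This is the main step. Let $u_1,\dots,u_q$ be either the blocks $z_1,\dots,z_m$, in which case $d=1$, or the single block $y$, in which case $d=j$. For a function $k$ on $\CC^d$ we write $\mathbf k=\sum_{i=1}^qk(u_i)$, and similarly for other functions.

Let $k\colon\CC^d\to[0,1]$ be smooth and supported in $\{|u|\leq2\}$, and let $0<\delta\leq1$. Define $S(k,\delta)\subset\Lambda_\delta$ to be the set obtained from $\supp k$ by rounding each real coordinate down to $5\delta\ZZ$.

\begin{lemma}\label{diagonal}
There is a constant $C_d\geq1$, depending only on $d$, with the following property. Let $0<\sigma\leq1$ and set $h=h_{S(k,\delta)}$. Let $W$ be a weight in all the coordinates other than $z_0$, such that for each $i$ the derivative of $W$ with respect to $u_i$ vanishes on $\{|u_i|<30\}$. Then, with cost $O(\sigma^2+\delta^2)$,
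$$b_\sigma(z_0)W\,\mathbf k\ \preceq\ C_d\,b_\sigma(z_0)W\,\mathbf h+C_d\frac{\sigma^2}{\delta^2}\,b_{30\sigma}(z_0)W.$$
\end{lemma}

The point is that $\mathbf k$ and $\mathbf h$ have $q$ summands, while the coefficient of the last term does not grow with $q$.

\begin{proof}
Write $\tilde b=b_{30\sigma}(z_0)$. Every Hamiltonian used in this proof commutes with both $W$ and $\tilde b$. Indeed, they are built from functions of $W$, functions of $|z_0|$, functions of $z_0$ supported in $\{|z_0|<30\sigma\}$, and functions of a single block $u_i$ supported in $\{|u_i|<30\}$.

Let $J$ be a function of $W$ and $\tilde b$, and let $\gamma=\gamma_s$ be a family of maps. We write $\gamma\leq J$ if $\gamma$ is generated by a family of Hamiltonians which commute with $W$ and $\tilde b$, vanish for $s\leq s_0$, and are pointwise at most $J$. By \eqref{rules}, if $\gamma\leq J$ and $\gamma'\leq J'$ then $\gamma\gamma'\leq J+J'$. The condition $\gamma\leq J$ is also invariant under conjugation by symplectomorphisms which preserve $U$, $W$ and $\tilde b$.

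\medskip

\noindent\emph{Step 1: Slicing the weight.} Let $\xi_1,\dots,\xi_N$ be the $N=6^{2d}$ points of $\delta\{0,1,\dots,5\}^{2d}$, and set $h_\mu(u)=h(u-\xi_\mu)$. Each $u\in\supp k$ lies within distance $\delta/\sqrt2$ of a point $v+\xi_\mu$ with $v\in S(k,\delta)$. For this $\mu$,
\begin{equation}\label{cover}
h_\mu(u')=1\quad\text{whenever}\quad|u'-u|\leq\delta/4.
\end{equation}
The Hamiltonian vector field of each $h_\mu$ has norm at most $\sup|\nabla b|/\delta$. Set
$$t_0=\frac{\delta^2}{4N\sup|\nabla b|}.$$
For integers $\nu\geq2$, define
$$w_\nu=t_0\,\theta(W/t_0-\nu),\qquad\beta_\nu=\theta(W/t_0-\nu+2),\qquad w=\sum_{\nu\geq2}w_\nu.$$
These functions vanish where $W$ does, and for bounded $s$ only finitely many of them are nonzero. We have $0\leq w_\nu\leq t_0$, the function $\beta_\nu$ equals $1$ near $\supp w_\nu$, and
\begin{equation}\label{slices}
W-3t_0\leq w\leq W,\qquad\sum_{\nu\geq2}\beta_\nu\leq W/t_0+1.
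\end{equation}
In the next two steps we fix $\nu$ and set
$$V=b_\sigma(z_0)w_\nu,\qquad f=\phi_{V\mathbf h},\qquad f_\mu=\phi_{V\mathbf h_\mu}.$$

\medskip

\noindent\emph{Step 2: Covering.} We claim that
\begin{equation}\label{step2}
(f_N\cdots f_1)^{-1}\phi_{V\mathbf k}\leq0.
\end{equation}
Given a point $x$ and a time $t\in[0,1]$, set $x_0=x$ and $x_\mu=\phi^t_{V\mathbf h_\mu}(x_{\mu-1})$. All these flows preserve $V$. So, by \eqref{rules}, the path $\phi^{-t}_{V\mathbf h_1}\cdots\phi^{-t}_{V\mathbf h_N}\phi^t_{V\mathbf k}$ is generated by the Hamiltonian whose value at $(t,x)$ is
$$V(x)\sum_{i=1}^q\Big(k\big(u_i(x_N)\big)-\sum_{\mu=1}^Nh_\mu\big(u_i(x_{\mu-1})\big)\Big).$$
On the region $\{|u_i|<30\}$, the $u_i$-component of the vector field of $V\mathbf h_\mu$ is $VX_{h_\mu}(u_i)$. Since $h_\mu$ is supported in $\{|u|<25\}$, this region is invariant, and within it each of the $N$ flows moves $u_i$ by at most $\delta/(4N)$. So, if $u_i(x_N)$ lies in $\supp k$, then all the points $u_i(x_{\mu-1})$ lie within $\delta/4$ of it. By \eqref{cover}, the $i$th summand is then nonpositive. If $u_i(x_N)$ does not lie in $\supp k$, it is clearly nonpositive. This proves \eqref{step2}.

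\medskip

\noindent\emph{Step 3: Removing the conjugations.} We claim that, for each $\mu$,
\begin{equation}\label{step3}
f^{-1}f_\mu\leq1080\,\sigma^2\beta_\nu\tilde b.
\end{equation}
Choose a function $H$, compactly supported in $\{|u|<30\}$, whose time one map translates $\supp h$ by $\xi_\mu$. Let $g$ be the time one map of $b_{3\sigma}(z_0)\sum_iH(u_i)$. It preserves $U$, $W$ and $|z_0|$. It is the identity where $|z_0|\geq6\sigma$, and it acts by $\phi_H$ on each of the $q$ blocks where $|z_0|<3\sigma$. Hence $(V\mathbf h)\circ g^{-1}=V\mathbf h_\mu$, and so $f_\mu=gfg^{-1}$.

Let $T(z_0)$ be a linear Hamiltonian for translation by $9\sigma$, cut off along $\{|z_0|\leq6\sigma\}$ so as to be supported in $\{|z_0|<30\sigma\}$. Then $|T|\leq270\sigma^2\tilde b$. For $\tau=\phi_{\beta_\nu T}$ we therefore have
$$\tau^{\pm1}\leq270\,\sigma^2\beta_\nu\tilde b.$$
Let $x\in\supp V$. Since $\beta_\nu=1$ near $x$ and $\beta_\nu$ is independent of $z_0$, the map $\tau^{-1}$ acts on $x$ by applying $\phi_T^{-1}$ to the coordinate $z_0$. Now $|z_0(x)|\leq2\sigma$, whereas $\phi_T$ maps $\{|z_0|\leq6\sigma\}$ into $\{|z_0|\geq3\sigma\}$. So $\tau^{-1}(x)$ lies in $\{|z_0|>6\sigma\}$ and is fixed by $g$. Thus $\tau g^{-1}\tau^{-1}$ fixes $\supp V$ pointwise, and hence commutes with $f$.

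Set $\gamma=(g\tau g^{-1})\tau^{-1}=g(\tau g^{-1}\tau^{-1})$. It follows that $f_\mu=\gamma f\gamma^{-1}$, and so
$$f^{-1}f_\mu=(f^{-1}\gamma f)\gamma^{-1}.$$
This is a product of four conjugates of $\tau^{\pm1}$ by maps which preserve $U$, $W$ and $\tilde b$. The claim \eqref{step3} follows.

\medskip

\noindent\emph{Step 4: Summing the slices.} By \eqref{telescope}, \eqref{step2} and \eqref{step3}, we have
$$f^{-N}\phi_{V\mathbf k}\leq1080N\sigma^2\beta_\nu\tilde b.$$
The Hamiltonians constructed here vanish for those $s$ for which $\beta_\nu$ vanishes identically. As $\nu$ varies, the functions $b_\sigma(z_0)w_\nu\mathbf k$ commute with each other, and so do the functions $b_\sigma(z_0)w_\nu\mathbf h$. Applying \eqref{telescope} again, and then \eqref{slices}, we get
$$\phi_{Nb_\sigma(z_0)w\mathbf h}^{-1}\,\phi_{b_\sigma(z_0)w\mathbf k}\leq1080N\sigma^2\,\tilde b\,(W/t_0+1).$$
Compose on the left with the inverse of the time one map of $1080N\sigma^2\tilde bW/t_0$. This shows that
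$$b_\sigma(z_0)w\,\mathbf k\preceq Nb_\sigma(z_0)w\,\mathbf h+1080N\frac{\sigma^2}{t_0}\,\tilde bW$$
with cost $1080N\sigma^2$. By \eqref{slices} and Lemma \ref{calc}(1), we may replace $w$ by $W$ on both sides for a further cost of $3qt_0$. Since $N$ and $t_0/\delta^2$ depend only on $d$, the proof is complete.
\end{proof}

\subsection{From one scale to the next}

Let $C_1$ be the constant of Lemma \ref{diagonal} for $d=1$.

\begin{proposition}\label{descend}
Let $\alpha$ be a weight in $y$ and let $\ell\geq1$. Then
$$\alpha Y'_\ell\preceq25C_1\,\alpha\Big(Y_{\ell+1}+\frac{\lambda^4}{m}Y_{\ell-1}\Big)$$
with cost $O(r_\ell)$. The implied constant depends only on $\lambda$ and $m$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{diagonal} to the blocks $z_1,\dots,z_m$, with
$$\sigma=r_\ell,\qquad\delta=r_{\ell+1},\qquad k=b_1,\qquad W=\frac{\alpha\chi}{m\sigma^2}\prod_{i=1}^mX(z_i).$$
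With $S=S(b_1,\delta)$, this gives
\begin{equation}\label{split}
\alpha Y'_\ell\preceq\sum_{i=1}^mC_1b_\sigma(z_0)Wh_S(z_i)+C_1\lambda^2b_{30\sigma}(z_0)W.
\end{equation}
Since $30\sigma\leq\lambda\sigma=r_{\ell-1}$, the last term is at most $C_1\lambda^4\alpha Y_{\ell-1}/m$.

Now fix $i$, and let $W_i$ be $C_1W$ with the factor $X(z_i)$ omitted. The $i$th summand in \eqref{split} is $W_ib_\sigma(z_0)h_S(z_i)$, and we have
\begin{align*}
W_i\,b_\sigma(z_0)h_S(z_i)&\preceq|S|\,W_i\,b_\sigma(z_0)b_\delta(z_i)\\
&\preceq|S|\,W_i\,b_\delta(z_0)b_\sigma(z_i)\\
&\preceq|S|\,\sigma^2\,W_i\,b_\delta(z_0)X(z_i).
\end{align*}
The first and third relations come from Lemma \ref{lattice}, at the scales $\delta$ and $\sigma$ respectively. The second is Lemma \ref{calc}(4) for the exchange of $z_0$ and $z_i$. This exchange is the time one map of a unitary flow with a quadratic Hamiltonian. We only need it on $\{|z_0|^2+|z_i|^2\leq8\sigma^2\}$, so after cutting off the Hamiltonian has size $O(\sigma^2)$.

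Since $|S|\leq25\delta^{-2}$, the last function is at most $25C_1\alpha Y_{\ell+1}/m$. The $m+1$ terms on the right of \eqref{split} commute with each other, and so do $\alpha Y_{\ell+1}$ and $\alpha Y_{\ell-1}$. We conclude by Lemma \ref{calc}(3).
\end{proof}

\subsection{Using thinness}

Let $K\subset\{|y|\leq1\}$ be thin. For $\ell\geq2$ set $\delta_\ell=r_\ell^{2/3}$. Choose a smooth function $k_\ell\colon\CC^j\to[0,1]$ which equals $1$ on the $\delta_\ell/2$-neighborhood of $K$ and is supported in its $\delta_\ell$-neighborhood. Since $\delta_{\ell+1}<\delta_\ell/2$, each of these functions is constant near the supports of the later ones. In particular, they commute.

\begin{proposition}\label{thin}
There is a constant $C_K$, depending only on $K$, $j$, $\lambda$ and $m$, with the following property. Let $\ell\geq2$, and let $c(s)$ be a smooth function with values in $[0,\bar c]$ which vanishes for $s\leq s_0+1$. Then $c\,k_\ell(y)Y_\ell\preceq0$ with cost $C_K(1+\bar c)\delta_\ell$.
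\end{proposition}

\begin{proof}
In this proof $C$ denotes various constants which depend only on $K$, $j$, $\lambda$ and $m$. Set $\sigma=r_\ell$ and $\delta=\delta_\ell$, so that $\sigma^2/\delta^2=\delta$, $\sigma\leq\delta$ and $30\sigma\leq1$. As $K$ is thin, the set $S=S(k_\ell,\delta)$ satisfies $|S|\delta^{2j}\leq C\delta$. Let
$$W=c\,\sigma^{-2}\chi(\zeta)X(y)\prod_{i=1}^mX(z_i).$$
Apply Lemma \ref{diagonal} to the block $y$, then Lemma \ref{lattice} to the block $y$, and finally Lemma \ref{lattice} to the block $z_0$ at the scale $30\sigma$. We get
\begin{align*}
c\,k_\ell Y_\ell=b_\sigma(z_0)Wk_\ell(y)&\preceq C\,b_\sigma(z_0)Wh_S(y)+C\delta\,b_{30\sigma}(z_0)W\\
&\preceq C\delta\,b_{30\sigma}(z_0)W\\
&\preceq C\delta\sigma^2X(z_0)W,
\end{align*}
with total cost at most $C\delta$. In the second relation we have used the fact that $b_{30\sigma}(z_0)W$ commutes with both $b_\sigma(z_0)Wh_S(y)$ and $b_\sigma(z_0)W$. The last function is at most $C\bar c\delta$, and Lemma \ref{calc}(1) finishes the proof.
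\end{proof}

\subsection{Completion of the proof of Theorem \ref{strip}}\label{finish}

The constant $C_1$ is independent of $\lambda$ and $m$. So we may now set, in this order,
$$A=61\cdot30^2\cdot25\,C_1,\qquad B=4A,\qquad\lambda=B^3,\qquad m=\lceil2AB\lambda^4\rceil.$$
These are absolute constants, and they satisfy
$$\frac{A\lambda^4}{m}\leq\frac1{2B}\qquad\text{and}\qquad\delta_\ell=B^{2-2\ell}.$$

Let $K\subset\{|y|\leq1\}$ be thin. Choose $\ell_0\geq1$ so large that
\begin{equation}\label{tail}
\sum_{\ell>\ell_0}C_K(1+B^\ell)\delta_\ell\leq1.
\end{equation}
Set $\kappa_\ell=\theta(s-\ell+\ell_0)\,k_\ell(y)$ for $\ell>\ell_0$, and $\kappa_\ell=0$ otherwise. The family we want is
$$F=Y_0\sum_\ell\kappa_\ell.$$

\begin{lemma}\label{main}
We have $F\preceq0$ with delay $0$ and with a cost $e$ which is independent of $j$ and $K$.
\end{lemma}

\begin{proof}
Every family written in this proof is a function of $s$, the moduli of $\zeta_1,\zeta_2,z_0,\dots,z_m$, and the $k_\ell(y)$. So they all commute. For $\ell\geq0$, define the weights
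$$\alpha_\ell=2B^\ell\sum_{i>\ell}\kappa_i,$$
and set $\alpha_{-1}=0$. The weight $\alpha_\ell$ vanishes for $s\leq s_\ell+1$, where $s_\ell=\max(\ell-\ell_0,0)$ tends to infinity.

Lemma \ref{toric}, with $u=z_0$ and $r=\lambda$, gives $\alpha_0Y_0\preceq61\alpha_0Y_1$. Hence
\begin{equation}\label{top}
\alpha_0Y_0\preceq A\alpha_0Y_1.
\end{equation}
Next, divide $\sum_{\ell\geq1}\alpha_\ell Y_\ell$ into $m$ equal parts. Applying Lemma \ref{toric} to the $i$th part, with $u=z_i$ and $r=30$, we get
$$\sum_{\ell\geq1}\alpha_\ell Y_\ell\preceq61\cdot30^2\sum_{\ell\geq1}\alpha_\ell Y'_\ell.$$
Apply Proposition \ref{descend} to the $\ell$th term on the right, with delay $s_\ell$, and sum using Lemma \ref{calc}(3). This yields
\begin{equation}\label{rest}
\sum_{\ell\geq1}\alpha_\ell Y_\ell\preceq\sum_{\ell\geq1}\alpha_\ell\Big(AY_{\ell+1}+\frac1{2B}Y_{\ell-1}\Big).
\end{equation}
The total cost of \eqref{top} and \eqref{rest} is $O(1)+\sum_{\ell\geq1}O(r_\ell)$. The block $y$ has not been moved, so this is bounded by an absolute constant $e_0$. Adding the two relations and subtracting the right hand side, we find that the family
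$$\Delta=\sum_{\ell\geq0}\Big(\alpha_\ell-A\alpha_{\ell-1}-\frac1{2B}\alpha_{\ell+1}\Big)Y_\ell$$
satisfies $\Delta\preceq0$ with cost $e_0$ and delay $0$.

We have $\alpha_{\ell+1}\leq B\alpha_\ell$ for $\ell\geq0$, and $B\alpha_{\ell-1}=\alpha_\ell+2B^\ell\kappa_\ell$ for $\ell\geq1$. So the coefficient of $Y_0$ in $\Delta$ is at least $\alpha_0/2=\sum\kappa_\ell$. For $\ell\geq1$, the coefficient of $Y_\ell$ is at least
$$\alpha_\ell-\tfrac14(\alpha_\ell+2B^\ell\kappa_\ell)-\tfrac12\alpha_\ell\geq-B^\ell\kappa_\ell.$$
Therefore
$$F\leq\Delta+\sum_{\ell>\ell_0}B^\ell\kappa_\ell Y_\ell.$$
By Proposition \ref{thin}, we have $B^\ell\kappa_\ell Y_\ell\preceq0$ with cost $C_K(1+B^\ell)\delta_\ell$ and delay $\ell-\ell_0-1$. Lemma \ref{calc} and \eqref{tail} now give $F\preceq0$ with cost $e=e_0+1$.
\end{proof}

Fix $0<\epsilon<\frac16$ such that $\chi=1$ near $\{|\zeta-(0,\frac12)|\leq\epsilon\}$, and set
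$$Z=\big\{|\zeta-(0,\tfrac12)|\leq\epsilon,\ |z_0|\leq\epsilon,\dots,|z_m|\leq\epsilon\big\}\times K.$$
Each $F_s$ is nonnegative, and near $Z$ it is equal to the constant
$$f(s)=\lambda^{-2}\sum_{i\geq1}\theta(s-i),$$
which is nondecreasing and unbounded in $s$. By Lemma \ref{main}, Proposition \ref{embed} applies. It maps $I\times[-1,\infty)\times Z$ into $(0,2)\times[-1,2e+2)\times U$, and on this set every coordinate is bounded by an absolute constant.

It remains to rescale. Given $K$ as in Theorem \ref{strip}, carry out the construction for the thin set $\epsilon K$. Consider the map $x\mapsto\epsilon x+x_*$, where $x_*$ has $(t,p)=(\frac32,-\epsilon)$, $\zeta=(0,\frac12)$, and all other coordinates zero. It takes $\Sigma\times\overline{P^{m+3}(1)}\times K$ into $I\times[-1,\infty)\times Z$, and takes $\{p\leq1\}$ to $\{p\leq0\}$. Conjugation by this map preserves the class of symplectomorphisms. So the conjugate of the map from Proposition \ref{embed} has all the required properties, for an absolute constant $R$. This proves Theorem \ref{strip}, and with it Theorem \ref{one}. \qed

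\section{Proof of Theorem \ref{two}.}

\subsection{A single fold}

We use the folding construction of Lalonde and McDuff \cite{lm}; see also \cite{sc}. We recall the proof in order to record that the embedding can be taken to fix the unit polydisk.

\begin{lemma}\label{fold}
Let $S>2$ and $\eta>0$. There is a symplectic embedding of a neighborhood of $\overline{D(S)}\times\overline{D(1)}$ into $D(\frac S2+1+\eta)\times D(2+\eta)$ which is the identity on $\overline{D(1)}\times\overline{D(1)}$.
\end{lemma}

\begin{proof}
Identify $D(2+\eta)$ with $(0,2+\eta)\times(0,1)$ in such a way that $\overline{D(1)}$ lies in $(0,1+\frac\eta4)\times(0,1)$. Cutting off a horizontal translation, we obtain a function $H$, compactly supported in $D(2+\eta)$, such that $0\leq H\leq1+\frac\eta4$ and $\phi_H$ displaces $\overline{D(1)}$. Set $l=1+\frac\eta2$. Choose a nondecreasing function $\beta(t)$ which equals $0$ near $(-\infty,0]$, equals $1$ near $[l,\infty)$, and satisfies $\beta'H\leq1$.

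In the $(t,p)$-plane, consider the rectangles
$$Q_1=[-\tfrac S2,0]\times[0,1],\qquad Q=[-\tfrac S2,l]\times[0,1],\qquad Q_2=[2l,2l+\tfrac S2]\times[0,1],$$
and the segment $J=[0,2l]\times\{0\}$. Any neighborhood of $Q_1\cup J\cup Q_2$ contains an open disk of area greater than $S$. So $\overline{D(S)}$ has an area preserving embedding into any such neighborhood, and we can arrange that $\overline{D(1)}$ is mapped into the interior of $Q_1$. Follow this embedding by the suspension
$$(t,p,z)\mapsto\big(t,\,p+\beta'(t)H(z),\,\phi_H^{\beta(t)}(z)\big).$$
The image of $\overline{D(S)}\times\overline{D(1)}$ now lies over a small neighborhood of $Q\cup J\cup Q_2$. Its fibers lie in $\overline{D(1)}$ over points near $Q_1$, and in $\phi_H(\overline{D(1)})$ over points near $Q_2$.

Next, apply an area preserving immersion of this neighborhood which is the identity near $Q$, translates $Q_2$ onto $Q_1$, and leads $J\smallsetminus Q$ around the outside of $Q$, staying close to it. The only double points pair a point near $Q_1$ with a point near $Q_2$. The fibers over such points are disjoint, so the composite map is an embedding.

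The image lies over a small neighborhood of $Q$, and $Q$ has area $\frac S2+1+\frac\eta2$. We finish by embedding this neighborhood in $D(\frac S2+1+\eta)$. On $\overline{D(1)}\times\overline{D(1)}$, the result is the product of an area preserving embedding with the identity. Any two area preserving embeddings of a closed disk into an open disk differ by a symplectomorphism of the latter, so we can make this restriction the identity.
\end{proof}

\subsection{Repeated folding}

Let $n_0$ and $R$ be as in Theorem \ref{one}. Given $a>2$, set $\eta=(a-2)/4$ and define
$$S_0=R,\qquad S_{i+1}=\tfrac12S_i+1+\eta.$$
These numbers are greater than $2$ and converge geometrically to $2+2\eta<a$. Choose $k$ with $S_k<a$. Apply Lemma \ref{fold} $k$ times, using a new factor $\overline{D(1)}$ each time. This embeds a neighborhood of $\overline{D(R)}\times\overline{P^k(1)}$ into $P^{k+1}(a)$, by a map which is the identity on $\overline{P^{k+1}(1)}$.

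Now let $n\geq n_0(k+1)$. Take the product of $n_0$ of these embeddings with the identity on the remaining factors. After reordering the coordinates, we obtain a symplectic embedding
$$\Psi\colon P^{n_0}(R)\times P^{n-n_0}(1+\eta')\to P^n(a),$$
for some $\eta'>0$, which is the identity on $L^n$.

By Theorem \ref{one}, there are compactly supported Hamiltonian diffeomorphisms $\phi_i$ of $P^{n_0}(R)$ such that the tori $\phi_i(L^{n_0})$ are pairwise disjoint. Multiply their Hamiltonians by a function which is compactly supported in $P^{n-n_0}(1+\eta')$ and equals $1$ near $L^{n-n_0}$. Pushing forward by $\Psi$, we get compactly supported Hamiltonian diffeomorphisms of $P^n(a)$ which take $L^n$ to the pairwise disjoint tori
$$\Psi\big(\phi_i(L^{n_0})\times L^{n-n_0}\big).$$
This proves Theorem \ref{two}. \qed

\end{document}
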